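\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}
\newtheorem{prop}{Proposition}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\gr}{gr}

\title{The Fr\"oberg conjecture in every fixed degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, for every $D$, the Fr\"oberg conjecture is true up to degree $D$ as soon as the number of variables exceeds a bound depending only on $D$. The result holds over every infinite field, for any number of generic forms of any degrees at least two, and however far $D$ lies beyond the first Koszul relations. It follows that the full conjecture holds for at least $\varepsilon n^d$ forms of degree $d$ in $n\gg0$ variables, and that a generic form of degree $2d$ in many variables is a sum of the expected number of squares.
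\end{abstract}

\maketitle

\section{Introduction}

Consider $r$ generic forms of degrees $d_1,\dots,d_r$ in the polynomial ring $R=k[x_1,\dots,x_n]$ over an infinite field, and let $I$ be the ideal they generate. The Fr\"oberg conjecture \cite{Fr} predicts that $R/I$ has Hilbert series
\begin{equation}\label{eq:froberg}
\left[\frac{\prod_{i=1}^r(1-t^{d_i})}{(1-t)^n}\right],
\end{equation}
where the brackets discard the first non-positive coefficient and all later ones. It is known for $r\le n$, for $n\le 3$ by Fr\"oberg \cite{Fr} and Anick \cite{An}, and for $r=n+1$ in characteristic zero by Stanley \cite{St} and Watanabe \cite{Wa}.

Another line of work proceeds one degree at a time. For forms of equal degree $d$, Hochster and Laksov \cite{HL} settled degree $d+1$. Partial results in higher degrees are due to Aubry \cite{Au}, Migliore and Mir\'o-Roig \cite{MM}, and Nenashev \cite{Ne}, and for unequal degrees to Blomenhofer and Casarotti \cite{BC}. Recently Boij, Dannetun and Lundqvist \cite{BDL} settled degree $d+2$ for $d>2$, as well as all degrees up to $2d-1$ for $n$ large. They note that their method cannot reach degree $2d$, where the Koszul relations begin.

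Our main result covers every degree and allows the generators to have different degrees.

\begin{theorem}\label{thm:main}
For every $D$ there is an $N$ with the following property. Let $k$ be an infinite field, let $n\ge N$, and let $I\subseteq k[x_1,\dots,x_n]$ be generated by any number of generic forms of any degrees $d_i\ge2$. Then the Hilbert series of $R/I$ agrees with \eqref{eq:froberg} up to degree $D$.
\end{theorem}

Linear generators only reduce the number of variables, and generators of degree above $D$ play no role. So, apart from these, the conjecture has at most finitely many exceptions $(n;d_1,\dots,d_r)$ in any given degree, once we disregard generators beyond the first $\dim_kR_e$ of each degree $e$. When there are many generators, we obtain the whole series.

\begin{corollary}\label{cor:dense}
Fix $d\ge2$ and $\varepsilon>0$, and let $n$ be sufficiently large. Then the Fr\"oberg conjecture is true in all degrees for every sequence $d_1,\dots,d_r\ge2$ in which $d$ occurs at least $\varepsilon n^d$ times.
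\end{corollary}

Degree $2d$ gives, for large $n$, the case of squares in Ottaviani's conjecture on generic ranks \cite[Conjecture 1.2]{LORS}.

\begin{corollary}\label{cor:squares}
Fix $d\ge2$ and let $n$ be sufficiently large. The least number of squares needed to express a generic complex form of degree $2d$ in $n$ variables is the smallest $s$ such that $s\dim R_d-\binom s2\ge\dim R_{2d}$.
\end{corollary}

The main difficulty lies at the critical numbers of generators, where the predicted coefficient of $t^D$ changes sign. There we specialize the forms so that the Koszul homology $H_1$ and the quotient $H_0$ are both under control in degree $D$, and we cancel one against the other by a first order deformation. The deformation has too few parameters for a dimension count. Instead, we construct it from the discrete Fourier transform, whose matrix has non-zero Vandermonde minors and yet is a product of boundedly many maps acting on only two tensor factors.

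Section \ref{sec:prelim} describes the limit of the Fr\"oberg series for large $n$. In Section \ref{sec:matrices} we show that generic matrices of forms have maximal rank when source and target differ enough in dimension, and in Section \ref{sec:noncritical} we deduce the conjecture away from the critical numbers. Section \ref{sec:fourier} removes the condition on the dimensions for a special class of algebras. Theorem \ref{thm:main} and its corollaries are proved in Section \ref{sec:critical}. In Section \ref{sec:discussions} we compare with earlier work and describe the limits of the method.

\section{The Fr\"oberg series in many variables}\label{sec:prelim}

All conditions we need are open, so we may assume that $k$ is algebraically closed. We fix $D$, and the degrees of generators and of graded pieces that we consider are at most $D$. We use repeatedly that, for linear maps $\varphi,\psi$ between the same spaces and generic $\tau\in k$,
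\begin{equation}\label{eq:perturb}
\rank(\varphi+\tau\psi)\ge\rank\varphi+\rank\bigl(\psi\colon\ker\varphi\to\coker\varphi\bigr).
\end{equation}

A sequence $f=(f_1,\dots,f_r)$ of forms of positive degree is \emph{$D$-regular} on a graded algebra $B$ if each $f_i$ is injective on $B/(f_1,\dots,f_{i-1})$ in target degrees at most $D$. The long exact sequences of Koszul homology show that this is equivalent to each of the following:
\begin{itemize}
\item $H_1(f;B)$ vanishes in degrees at most $D$;
\item the Hilbert series of $B/(f)$ is $\prod(1-t^{\deg f_i})$ times that of $B$, modulo $t^{D+1}$.
\end{itemize}
They also show that $H_i(f;B)$ then vanishes in degrees at most $D+1$ for $i\ge2$. Being $D$-regular is open, independent of the order, and preserved by passing to subsequences and by adjoining variables to $B$.

For $f$ in a polynomial ring $R$ in $\nu$ variables, let $\chi_j(f)$ be the coefficient of $t^j$ in $\prod(1-t^{\deg f_i})/(1-t)^\nu$. Suppose that $f$ is $(D-1)$-regular and that $u$ is a subsequence of $s$ forms of degree $d$. We say that $u$ \emph{detects the syzygies} of $f$ if the map
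\[
H_1(f)_D\longrightarrow (R/(f))_{D-d}^{\,s},
\]
which takes a syzygy to its coefficients at $u$, is injective. For empty $u$ this says that $f$ is $D$-regular.

\begin{lemma}\label{lem:detect}
Let $\mathfrak a=(f\setminus u)+(u)^2$. Then $u$ detects the syzygies of $f$ if and only if $\dim(R/\mathfrak a)_D\le\chi_D(f)+s\chi_{D-d}(f)$. In particular, this is an open condition on $(D-1)$-regular sequences.
\end{lemma}

\begin{proof}
Let $(F_\bullet,\partial)$ be the degree $D$ part of the Koszul complex, and let $\Sigma\subseteq F_1$ consist of the vectors whose coefficients at $u$ lie in $(f)$. Then $\partial F_2\subseteq\Sigma$ and $\partial\Sigma=\mathfrak a_D$, and the condition says that $\partial$ is injective on $\Sigma/\partial F_2$. The homology vanishes for $i\ge2$, so $\dim F_1/\partial F_2=\dim R_D-\chi_D(f)$. Finally, $\dim F_1/\Sigma=s\chi_{D-d}(f)$.
\end{proof}

From now on, all objects, including the field, depend on a parameter $n$ running through an infinite set of integers, and assertions are made for all sufficiently large $n$. Degrees and real constants are fixed. We may always pass to a subsequence, since an assertion that fails does so along a subsequence. For the same reason, an assertion proved for all sequences holds uniformly when applied to many objects for each $n$.

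Consider forms of degrees at least two in $\nu$ variables, $r_e$ of which have degree $e$. They have \emph{type} $(z,\alpha)$, where $z>0$ and $\alpha=(\alpha_2,\dots,\alpha_D)\ge0$, if $\nu/n\to z$ and $r_e/n^e\to\alpha_e$ for all $e$. In this case $\chi_j/n^j\to P_j(z,\alpha)$, where
\[
\sum_jP_j(z,\alpha)t^j=\exp\Bigl(zt-\sum_e\alpha_et^e\Bigr).
\]
With $P_j=0$ for $j<0$, differentiation gives
\begin{equation}\label{eq:P}
\frac{\partial P_j}{\partial z}=P_{j-1},\qquad
\frac{\partial P_j}{\partial\alpha_e}=-P_{j-e},\qquad
jP_j=zP_{j-1}-\sum_ee\alpha_eP_{j-e}.
\end{equation}
Let $\Omega_j$ be the open set of types where $P_1,\dots,P_j>0$, and put $\rho_j=P_j/P_{j-1}$ on $\Omega_j$. We write $\mathbf 1_d$ for the unit vector in the direction of $\alpha_d$.

\begin{lemma}\label{lem:numerics}
\begin{enumerate}[label=\alph*)]
\item There are $0=z_1(\alpha)\le z_2(\alpha)\le\cdots$ such that $\Omega_j=\{z>z_j(\alpha)\}$.
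\item For $j\ge2$ we have $j\rho_j\le(j-1)\rho_{j-1}$ and $\partial\rho_j/\partial z=1-\rho_j/\rho_{j-1}$ on $\Omega_j$.
\item Both $P_j$ and $\rho_j$ tend to $0$ as $z$ decreases to $z_j(\alpha)$. If $z_j(\alpha)>0$, then $(z_j(\alpha),\alpha)\in\Omega_{j-1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part a) and the derivative in b) follow from $\partial P_j/\partial z=P_{j-1}$. By \eqref{eq:P}, we have $j\rho_j=z-\sum e\alpha_eP_{j-e}/P_{j-1}$. By induction $\rho_1\ge\dots\ge\rho_{j-1}$, so $P_{j-e}/P_{j-1}\ge P_{j-1-e}/P_{j-2}$. This gives the inequality in b).

If $z_j=0$, then c) follows from $\rho_i\le\rho_1=z$. Otherwise, evaluate at $z_j$ and let $i\le j$ be minimal with $P_i=0$. If $i<j$, then
\[
0\le(i+1)P_{i+1}=-\sum_e e\alpha_eP_{i+1-e}
\]
forces $\alpha_e=0$ for $e\le i+1$. This gives $P_i=z_j^i/i!\ne0$, a contradiction. Hence $i=j$.
\end{proof}

Let $A$ be the quotient of a polynomial ring in $\nu$ variables by a sequence $f$ of type $(z,\alpha)\in\Omega_j$. We call $A$ \emph{$j$-good} if, whenever $i\le j$ and $z_i(\alpha)<z'<z$, the sequence $f$ together with $\nu-\lfloor z'n\rfloor$ generic linear forms is $i$-regular. Then $\dim A_i=(P_i+o(1))n^i$ for $i\le j$, and a generic linear form is injective on $A$ up to degree $j$. A quotient of $A$ by generic linear forms is again $j$-good, provided that its type lies in $\Omega_j$.

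We also need a consequence of Green's hyperplane restriction theorem (\cite{Gr}, \cite[Theorem 4.2.12]{BH}). For a standard graded algebra $B$,
\begin{equation}\label{eq:green}
\dim B_j\le\binom{q+j-1}{j}\ \Longrightarrow\ (B/(\ell_1,\dots,\ell_q))_j=0
\end{equation}
for generic linear forms $\ell_i$. In particular, $\dim B_j\le q^j/j!$ suffices.

\section{Generic matrices of non-critical size}\label{sec:matrices}

In this section $A$ is $j$-good, $1\le e\le j$, and $m\to\infty$. Given subspaces $K\subseteq A_{j-e}^s$ and $J\subseteq A_j^m$, an $m\times s$ matrix $G$ with entries in $A_e$ induces a map
\[
K\longrightarrow A_j^m/J .
\]
We say that the pair $(K,J)$ is injective, surjective or of maximal rank if this map is so for generic $G$. Its \emph{index} is
\[
\ind(K,J)=\dim K-\dim(A_j^m/J).
\]
The pair is \emph{$\kappa$-tame} if $K$ projects onto the sum of all but at most $\kappa mn^e$ of the factors of $A_{j-e}^s$, and $J$ intersects trivially the sum of all but at most $\kappa m$ of the factors of $A_j^m$.

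Scaling rows and columns does not change the generic rank. By semicontinuity, we may therefore replace $K$ and $J$ by their associated graded spaces $\bigoplus U_l$ and $\bigoplus J_i$ with respect to any orderings of the factors. We call this \emph{splitting} the pair. It preserves the index. A column is \emph{full} if $U_l=A_{j-e}$, a row is \emph{full} if $J_i=0$, and the others are \emph{partial}. A $\kappa$-tame pair can be split so that at most $\kappa mn^e$ columns and $\kappa m$ rows are partial.

The following lemma is a version of the Horace method \cite{Hi}.

\begin{lemma}\label{lem:horace}
Let $e=1$ and $j\ge2$, and let $y\in A_1$ be injective on $A$ up to degree $j$. In a split pair with only full rows, choose some columns and assign distinct rows to them. Define two pairs on the remaining columns.
\begin{itemize}
\item The \emph{trace} lives over $A/yA$ in degree $j$. It has the images of the $U_l$ as columns, and full rows.
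\item The \emph{residual} lives over $A$ in degree $j-1$. It has columns $(U_l:y)\subseteq A_{j-2}$. Its rows have $J_i=U_l$ if row $i$ is assigned to column $l$, and $J_i=0$ otherwise.
\end{itemize}
Their indices add up to the original index. If both are injective, or both are surjective, then so is the original pair.
\end{lemma}

\begin{proof}
In each chosen column put $y$ in the assigned row and $0$ elsewhere, and take the other columns generic. The chosen $U_l$ and the remaining $y(U_l:y)$ are mapped into $yA_{j-1}^m$. After dividing by $y$ and cancelling the chosen columns, this restriction is the residual map. The induced map on the quotients is the trace map.
\end{proof}

A row assigned to a full column contributes nothing to the residual, and we delete it there.

We first treat pairs with only full rows and columns. Let $\pi$ denote $1$ or, in characteristic $p>0$, any power of $p$. Let $G^{[\pi]}$ be the matrix of $\pi$th powers of the entries of $G$.

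\begin{prop}\label{prop:free}
Let $A$ be $j$-good of type $(z,\alpha)$, let $s/(mn^e)\to\gamma$, and let $G$ be generic. If $\gamma<P_j/P_{j-e}$, then every $G^{[\pi]}\colon A^s\to A^m$ is injective in target degrees at most $j$. If $\gamma>P_j/P_{j-e}$, then $G$ is surjective in degree $j$.
\end{prop}

\begin{proof}
Suppose first that $e=1$, and use induction on $j$. For $j=1$ the columns are generic vectors in $A_1^m$, and there is nothing to prove for $\pi>1$.

Let $j\ge2$. Let $A^{(\mu)}$ be the quotient of $A$ that has $\mu$ variables left after factoring out part of a generic flag of linear forms. Fix $0<\delta<|\gamma-\rho_j(z)|$, where we suppress $\alpha$. Using Lemma \ref{lem:numerics}, choose $z'\in(z_j,z)$, $\mu_0=\lfloor z'n\rfloor$ and $c$ as follows.
\begin{itemize}
\item In the injective case, $\rho_j(z')=\delta$ and $c=-\rho_j(\mu_0/n)$.
\item In the surjective case, $P_j(z')<\delta^j/j!$ and $c=\delta$.
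\end{itemize}
Put $s_\mu=\lfloor mn(\rho_j(\mu/n)+c)\rfloor$. We show by induction on $\mu\ge\mu_0$ that the assertion holds for generic $m\times s_\mu$ matrices over $A^{(\mu)}$. For $A^{(\mu)}=A$ this implies the proposition, since $s\le s_\mu$ in the injective case and $s\ge s_\mu$ in the surjective case.

In the injective case $s_{\mu_0}=0$. In the surjective case $s_{\mu_0}\ge m\lfloor\delta n\rfloor$, so by \eqref{eq:green} each row can be spanned by columns of its own.

For the inductive step, let $\theta=\rho_j/\rho_{j-1}$, evaluated at $\mu/n$. It stays in a compact subset of $(0,1)$. By Lemma \ref{lem:numerics}b,
\[
q:=s_\mu-s_{\mu-1}=m(1-\theta+o(1)),\qquad
\frac{s_{\mu-1}}{(m-q)n}=\rho_{j-1}(\mu/n)+\frac c\theta+o(1).
\]
Apply Lemma \ref{lem:horace} with $q$ chosen columns. The trace is covered by the induction on $\mu$, and the residual by the induction on $j$. This settles surjectivity.

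For injectivity, apply the $\pi$th power of the same matrix to a vector $(a,b)$, where $b$ corresponds to the chosen columns, and suppose that the result is zero. The trace gives $a=ya'$. The $m-q$ unassigned rows then give $a'=0$, and finally $y^\pi b=0$ gives $b=0$.

Now let $e\ge2$. We may assume $\gamma>0$. Since $P_j/P_{j-e}=\rho_{j-e+1}\cdots\rho_j$, we can choose sizes $m_0=s,m_1,\dots,m_e=m$ such that $\lim m_{i-1}/(m_in)$ is smaller than $\rho_{j-e+i}$ for all $i$, respectively larger for all $i$. Let $G$ be a product of generic $m_i\times m_{i-1}$ matrices of linear forms. The $i$th factor, or its $\pi$th power, is used only in target degrees at most $j-e+i$, so the linear case applies to it.
\end{proof}

In the next result it is essential that $\kappa$ does not depend on $\delta$.

\begin{prop}\label{prop:tame}
For every compact $\Gamma\subset\Omega_j$ there is a $\kappa>0$ with the following property. Let $A$ be $j$-good with type in $\Gamma$, and let $(K,J)$ be $\kappa$-tame. If $|\ind(K,J)|\ge\delta mn^j$ for some constant $\delta>0$, then $(K,J)$ has maximal rank.
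\end{prop}

\begin{proof}
We use induction on $j$. The implied constants depend only on $\Gamma$ and $j$. Split the pair. If $e=j$, each column is zero or a generic vector of the target, and we are done. So assume $e<j$.

We may assume that the index has constant sign. Add full columns if it is negative, and delete full columns if it is positive, until $\ind/(mn^j)$ tends to a non-zero limit of size at most $\kappa$. Then
\begin{equation}\label{eq:s}
s=mn^e\bigl(P_j/P_{j-e}+O(\kappa)\bigr).
\end{equation}

Next we remove the partial rows. Give each of them $\dim A_e$ full columns of its own, put a basis of $A_e$ in these positions, and put zeros in the rest of the row. These rows define a surjective map. Replace $K$ by its kernel, delete the rows, and split again. The index is unchanged, and maximal rank for the new pair implies maximal rank for the old one. We now have only full rows, $O(\kappa)mn^e$ partial columns, the estimate \eqref{eq:s}, and
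\[
\ind/(mn^j)\to\delta',\qquad 0\neq\delta'=O(\kappa).
\]

If $e\ge2$, choose $m_1$ with $m_1\dim A_{j-e+1}=m\dim A_j+(\delta'/2+o(1))mn^j$, so that $m_1$ has order $mn^{e-1}$. Factor the map as
\[
K\longrightarrow A_{j-e+1}^{m_1}\longrightarrow A_j^m ,
\]
with generic matrices of degrees $1$ and $e-1$. Both have index $(\delta'/2+o(1))mn^j$. The first is $O(\kappa)$-tame and has maximal rank by induction. The second has maximal rank by Proposition \ref{prop:free}. Hence the composite has maximal rank.

If $e=1$, we apply Lemma \ref{lem:horace} repeatedly with generic linear forms, passing to the trace each time. At each step we choose $\lceil\sqrt\kappa\,m\rceil$ partial columns, or all that remain, together with $q$ full columns. After $O(\sqrt\kappa)n$ steps there are no partial columns left. Meanwhile, the number of variables changes by $O(\sqrt\kappa)n$ and the number of columns by $O(\sqrt\kappa)mn$. For small $\kappa$, the types therefore stay in a fixed compact subset of $\Omega_j$, and the residual at each step has index
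\[
mn^{j-1}P_{j-1}\bigl(\theta-1+q/m+O(\sqrt\kappa)\bigr).
\]
Here $P_{j-1}$ and $\theta=\rho_j/\rho_{j-1}\le1-1/j$ are evaluated at the original type.

As $q$ goes from $0$ to $\lfloor(1-\theta/2)m\rfloor$, this index passes from a negative to a positive value, both of order $mn^{j-1}$, in steps of size $O(n^{j-1})$. We can thus choose $q$ in this range so that the index is $\delta'mn^{j-1}+O(n^{j-1})$. The residual has at least $\theta m/2$ rows and is $O(\sqrt\kappa)$-tame. By induction, it is injective if $\delta'<0$ and surjective if $\delta'>0$.

The last trace has only full rows and columns, and its index is $\delta'mn^j(1+O(\sqrt\kappa))$. By Proposition \ref{prop:free} it has the same property as the residuals, and Lemma \ref{lem:horace} completes the proof.
\end{proof}

\section{The conjecture away from the critical numbers}\label{sec:noncritical}

The next lemma uses new variables to remove syzygies.

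\begin{lemma}\label{lem:adding}
Let $v$ be a $D$-regular sequence in a polynomial ring $S$. Let $q=(q_1,\dots,q_s)$ be forms of degree $d\ge2$ such that $(v,q)$ is $(D-1)$-regular, and put $A=S/(v,q)$. Let $G=(g_{il})$ be an $m\times s$ matrix with entries in $S_{d-1}$, and let $s'\le s$. Suppose that, over $A$,
\begin{enumerate}[label=(\roman*)]
\item every $G^{[\pi]}$ is injective in target degrees at most $D-2$;
\item the submatrix formed by the first $s'$ columns is injective in target degree $D-1$.
\end{enumerate}
In $S[X]=S[X_1,\dots,X_m]$, put $g_l=\sum_ig_{il}X_i$ and $f_l=q_l+g_l$. Then $(v,f)$ is $(D-1)$-regular, and $f_{s'+1},\dots,f_s$ detect its syzygies.
\end{lemma}

\begin{proof}
The sequence $(X,v,f)$ is $(D-1)$-regular, hence so is $(v,f)$.

Let $E_1,\dots,E_s$ be variables of degree $d$, and put $g_l^{[\pi]}=\sum_ig_{il}^\pi X_i$. We first prove the following claim.

\emph{If $Q\in A[E]$ is a form of degree $c\ge1$ in $E$ with coefficients in $A_a$, where $a+c\pi(d-1)\le D-2$, then $Q(g^{[\pi]})=0$ implies $Q=0$.}

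For $c=1$ this is (i). For $c\ge2$, differentiation with respect to $X_i$ gives $\sum_lg_{il}^\pi(\partial_lQ)(g^{[\pi]})=0$ for all $i$. By (i) and induction on $c$, all $\partial_lQ$ vanish. In characteristic zero we are done. In characteristic $p$ we get $Q=Q_1(E_1^p,\dots,E_s^p)$ with $Q_1(g^{[p\pi]})=0$, and induction applies to $Q_1$. This proves the claim.

Put $B=S/(v)$ and $\zeta=\dim A_D-\chi_D(v,q)$. Modulo $t^{D+1}$, the Hilbert series of $A[E]$ is that of $B$ plus $\zeta t^D$. Hence the surjection $A[E]\to\gr_{(q)}B$ is bijective in degrees below $D$, and its kernel $Z$ in degree $D$ has dimension $\zeta$.

Filter $B[X]$ by the powers of $(q)+(X)$. The associated graded ring is $A[E,X]/Z$ up to degree $D$, and $f_l$ is represented by $F_l=E_l+g_l$. So the initial ideal of $\mathfrak a=(f_1,\dots,f_{s'})+(f_{s'+1},\dots,f_s)^2$ contains the image of
\[
\mathfrak a'=(F_1,\dots,F_{s'})+(F_{s'+1},\dots,F_s)^2\subseteq A[E,X].
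\]

We show that $Z\cap\mathfrak a'=0$. This intersection is spanned by elements $Q$ that are homogeneous of some degree $c\ge1$ in $E$ and have coefficients in $A_{D-cd}$. Substituting $E=-g$ shows that $Q(g)=0$. If $c=1$, then $Q$ involves only $E_1,\dots,E_{s'}$, so $Q=0$ by (ii). If $c\ge2$, then $D-cd+c(d-1)\le D-2$, so $Q=0$ by the claim.

Since $A[E,X]=A[X][F_1,\dots,F_s]$, it follows that
\begin{align*}
\dim(B[X]/\mathfrak a)_D&\le\dim A[X]_D+(s-s')\dim A[X]_{D-d}-\zeta\\
&=\chi_D(v,f)+(s-s')\chi_{D-d}(v,f).
\end{align*}
Now apply Lemma \ref{lem:detect}.
\end{proof}

\begin{theorem}\label{thm:noncritical}
Let $f$ be generic forms of type $(z,\alpha)$. If $z>z_D(\alpha)$, then $f$ is $D$-regular. If $z<z_D(\alpha)$, then $f$ generates all forms of degree $D$.
\end{theorem}

\begin{proof}
We prove the first assertion by induction on $D$, the case $D=1$ being trivial. By the induction hypothesis, a quotient by generic forms with type in $\Omega_{D-1}$ is $(D-1)$-good.

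Call $(z,\alpha)$ \emph{attained} if the generic sequence in $\lfloor zn\rfloor$ variables with $\lfloor\alpha_en^e\rfloor$ forms of each degree $e$ is $D$-regular. Since $\Omega_D$ is open, and regularity survives deleting forms and adding variables, it suffices to show that every point of $\Omega_D$ is attained.

Suppose that $(z,\alpha)$ is attained. Let $\alpha'=\alpha+\beta\mathbf 1_d$ and $z'>z$ satisfy
\begin{equation}\label{eq:step}
(z,\alpha')\in\Omega_{D-1},\qquad 0\le\frac{\beta}{z'-z}<\frac{P_{D-1}}{P_{D-d}}(z,\alpha').
\end{equation}
Proposition \ref{prop:free}, with $j=D-1$ and $e=d-1$, gives both hypotheses of Lemma \ref{lem:adding} with $s'=s$. Hence $(z',\alpha')$ is attained.

Now let $(z,\alpha)\in\Omega_D$. Choose a piecewise linear path $\alpha(\tau)$, $0\le\tau\le1$, from $0$ to $\alpha$ that increases one coordinate at a time. Define $z(\tau)>z_D(\alpha(\tau))$ by
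\[
P_D(z(\tau),\alpha(\tau))=\tfrac12(1+\tau)P_D(z,\alpha).
\]
By Lemma \ref{lem:numerics} and the implicit function theorem, this is a piecewise smooth path in $\Omega_D$ ending at $(z,\alpha)$. Where $\alpha_d$ increases, \eqref{eq:P} gives $P_{D-1}\dot z>P_{D-d}\dot\alpha_d$. By compactness, every step of a sufficiently fine subdivision satisfies \eqref{eq:step}. The starting point has no forms and is attained, hence so is $(z,\alpha)$.

For the second assertion, choose $z'>z_D(\alpha)$ with $P_D(z',\alpha)<(z_D(\alpha)-z)^D/D!$. In $\lfloor z'n\rfloor$ variables, the generic quotient has dimension $(P_D(z',\alpha)+o(1))n^D$ in degree $D$. By \eqref{eq:green}, it vanishes in degree $D$ after restriction to the given number of variables.
\end{proof}

\section{Generic matrices of critical size}\label{sec:fourier}

Let $Y_0,\dots,Y_j$ be vector spaces of dimension $w\ge2$, where $w$ is prime to the characteristic. Let $Y_0'$ be the quotient of $Y_0$ given by the first $\lfloor w/2\rfloor$ coordinates. Put
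\[
T=Y_0\otimes Y_1\otimes\dots\otimes Y_j,\qquad T'=Y_0'\otimes Y_1\otimes\dots\otimes Y_j,\qquad M=\dim T=w^{j+1}.
\]
For $1\le a\le j$, a linear map from $T$ to $T$ or $T'$ is \emph{of kind $a$} if it is the tensor product of a map defined on $Y_0\otimes Y_a$ with the identity on the other factors.

\begin{lemma}\label{lem:fourier}
There are $C$ and $a_0,\dots,a_C$, depending only on $j$, with the following property. Let $Z\subseteq T^{C+1}$ be a subspace that projects onto the last $C$ factors. Then some block matrix
\[
\Psi\colon T^{C+1}\to T^C\oplus T',
\]
whose blocks in column $c$ are of kind $a_c$ for $c=0,\dots,C$, has maximal rank on $Z$.
\end{lemma}

\begin{proof}
Index the basis of $T$ by the integers $b=\sum b_aw^a<M$, where $b_a$ numbers the basis of $Y_a$. Let $\omega$ be a primitive $M$th root of unity, and let $L(\tau)$ be the matrix
\[
(\omega^{ib}\tau^b),\qquad 0\le i<\lfloor w/2\rfloor w^j,\quad 0\le b<M.
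\]
For any subspace $Z_0\subseteq T$, this matrix has maximal rank on $Z_0$ for generic $\tau$. Indeed, $\operatorname{diag}(\tau^b)Z_0$ tends to a coordinate subspace as $\tau\to0$. On a coordinate subspace, $(\omega^{ib})$ is a Vandermonde matrix with distinct nodes.

We factor $L(\tau)$ as in the fast Fourier transform \cite{CT}. The matrix $\operatorname{diag}(\tau^b)$ is a product of $j+1$ maps, each acting on one factor. Writing $i=\sum i_cw^c$, we have
\[
\omega^{ib}=\prod_{a+c\le j}\omega^{b_ai_cw^{a+c}}.
\]
For $c=0,\dots,j$ in turn, do the following. First apply the matrix $(\omega^{b_{j-c}i_cw^j})$ to $Y_{j-c}$, which replaces the digit $b_{j-c}$ by $i_c$. Then, for each $a<j-c$, apply the diagonal map $\omega^{b_ai_cw^{a+c}}$ to $Y_a\otimes Y_{j-c}$. At the end $Y_0$ carries the leading digit $i_j$, and we project it to $Y_0'$.

Each of these maps acts on at most two factors. A map on $Y_a\otimes Y_{a'}$ with $a,a'\ge1$ is conjugate to a map of kind $a'$ by the exchange of $Y_0$ and $Y_a$, which is of kind $a$. Hence
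\[
L(\tau)=L_C\cdots L_1,
\]
where $L_c$ is of kind $a_c$, only $L_C$ has target $T'$, and $C$ and the $a_c$ depend only on $j$. Put $a_0=1$.

By scaling column $0$ and using semicontinuity, we may assume that $Z=Z_0\oplus T^C$. Number the block rows $1,\dots,C+1$. In column $0$, put the identity in row $1$. In column $c\ge1$, put the identity in row $c$ and $-L_c$ in row $c+1$. The last $C$ columns form an injective map with cokernel $T'$, and column $0$ induces $L(\tau)\colon Z_0\to T'$. So $\Psi$ has maximal rank on $Z$ for generic $\tau$.
\end{proof}

Block matrices of this kind are realized by matrices of forms over the algebra
\[
\Lambda=\operatorname{Sym}(Y_1\oplus\dots\oplus Y_j)\big/\bigl((Y_1)^2+\dots+(Y_j)^2\bigr)=\bigoplus_{\sigma\subseteq\{1,\dots,j\}}Y_\sigma,
\]
where $Y_\sigma=\bigotimes_{a\in\sigma}Y_a$. Note that $\Lambda_j^w=T$ and $\Lambda_j^{\lfloor w/2\rfloor}=T'$.

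\begin{prop}\label{prop:exact}
For every compact $\Gamma\subset\Omega_j$ there is a $\kappa>0$ with the following property. Let $A$ be $j$-good with type in $\Gamma$, and let $m/n\to\varepsilon$ and $w/n\to\eta$, where $0<\eta\le\kappa\varepsilon$. Suppose that there is a graded surjection $A\to\Lambda$ whose kernel $\mathfrak b$ satisfies $\mathfrak b_j=\mathfrak b_eA_{j-e}$. Then every $\kappa$-tame pair $(K,J)$ has maximal rank.
\end{prop}

\begin{proof}
The ratio $M/(mn^j)$ has a positive limit. By Proposition \ref{prop:tame}, we may therefore assume that $\ind(K,J)=o(M)$. Split the pair, and reserve
\begin{itemize}
\item $m_0=Cw+\lfloor w/2\rfloor$ full rows;
\item $m_0\dim\mathfrak b_e$ full columns, called auxiliary;
\item $C+1$ further groups of $w^{e+1}$ full columns each, numbered $0,\dots,C$.
\end{itemize}
This takes $O(\kappa)m$ rows and $O(\kappa)mn^e$ columns, which are available for small $\kappa$.

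We construct a matrix $G^0$. Each reserved row gets a basis of $\mathfrak b_e$ in auxiliary columns of its own, and zeros elsewhere. These rows map $K$ onto $\mathfrak b_j^{m_0}$. Let $K'$ be the kernel. With respect to the remaining rows,
\[
\ind(K',J)=\ind(K,J)+m_0w^j=(C+\tfrac12+o(1))M.
\]

Choose subsets $\sigma_c\subseteq\{1,\dots,j\}$ of size $e$ with $a_c\in\sigma_c$, and let $\bar\sigma_c$ be their complements. Index the columns of group $c$ by a basis of $Y_0\otimes Y_{\sigma_c}$. Projecting the corresponding coordinates by $A_{j-e}\to\Lambda_{j-e}\to Y_{\bar\sigma_c}$ gives a map to $Y_0\otimes Y_{\sigma_c}\otimes Y_{\bar\sigma_c}=T$. Together these maps form a surjection $\phi\colon K'\to T^{C+1}$. Let $\phi'\colon K'\to T^C$ consist of its last $C$ components.

The pairs $(\ker\phi,J)$ and $(\ker\phi',J)$ are $O(\kappa)$-tame, with indices $(-\frac12+o(1))M$ and $(\frac12+o(1))M$. Choose the remaining rows of $G^0$ generic. By Proposition \ref{prop:tame}, they are injective on $\ker\phi$ and surjective on $\ker\phi'$. It follows that the map $K\to A_j^m/J$ induced by $G^0$ has cokernel
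\[
\Lambda_j^{m_0}=T^C\oplus T',
\]
and that its kernel $Z\subseteq K'$ satisfies $Z\cap\ker\phi=0$ and $\phi'(Z)=T^C$.

Let $\Psi$ be given by Lemma \ref{lem:fourier} for $\phi(Z)$. Since $a_c\in\sigma_c$, column $c$ of $\Psi$ is the tensor product of a linear map $Y_0\otimes Y_{\sigma_c}\to Y_{\sigma_c}^{m_0}$ with the identity on $Y_{\bar\sigma_c}$. Such a linear map is an $m_0\times w^{e+1}$ matrix with entries in $Y_{\sigma_c}\subseteq\Lambda_e$. Lift these matrices to $A_e$, place them in the reserved rows and the respective groups of columns, and extend by zero to a matrix $G^1$.

Multiplication by $Y_{\sigma_c}$ kills all summands of $\Lambda_{j-e}$ except $Y_{\bar\sigma_c}$. Hence the map $Z\to\Lambda_j^{m_0}$ induced by $G^1$ is $\Psi\phi$, which has maximal rank. By \eqref{eq:perturb}, so does $G^0+\tau G^1$ for generic $\tau$.
\end{proof}

\section{The critical case}\label{sec:critical}

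We need one more lemma, which provides a modest number of regular forms inside a given ideal.

\begin{lemma}\label{lem:sparse}
Let $X$ and $y$ be disjoint sets of $m$ and $m'$ variables, and let $2\le d\le D$. Then $k[X,y]$ contains a $D$-regular sequence of
$\lfloor m/2^D\rfloor\binom{\lfloor m'/2^D\rfloor}{d-1}$
forms of degree $d$ in the ideal $(X)$.
\end{lemma}

\begin{proof}
Group the variables of $X$ and of $y$ into blocks of size $2^D$, ignoring those left over. For each choice of one block from $X$ and $d-1$ distinct blocks from $y$, take a generic multilinear form in these blocks. The Koszul complex is multigraded by the blocks. A multidegree of total degree at most $D$ involves at most $D$ blocks, and so fewer than $2^D$ of the forms. These can be specialized to monomials in disjoint sets of variables, which form a regular sequence. Hence $H_1$ vanishes in each such multidegree.
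\end{proof}

\begin{theorem}\label{thm:dichotomy}
For $n$ sufficiently large in terms of $D$, every generic sequence of forms of degrees at least two in $n$ variables either is $D$-regular or generates $R_D$.
\end{theorem}

\begin{proof}
Suppose that there are counterexamples for infinitely many $n$, so that $D\ge2$. We discard the forms of degree above $D$. A counterexample has fewer than $\dim R_e$ forms of degree $e$, so we may assume that the counterexamples have a type $(1,\alpha)$.

Theorem \ref{thm:noncritical} gives $z_D(\alpha)=1$. By Lemma \ref{lem:numerics}, we have $P_D(1,\alpha)=0$ and $(1,\alpha)\in\Omega_{D-1}$. In particular, $\alpha_d>0$ for some $d$. Put
\[
j=D-1,\qquad e=d-1,\qquad\lambda=\frac{P_{D-1}}{P_{D-d}}(1,\alpha).
\]
Let $\Gamma\subset\Omega_{D-1}$ be a compact neighbourhood of $(1,\alpha)$, and let $\kappa$ be given by Proposition \ref{prop:exact}. Fix $0<\delta<\min(\frac12,\kappa,\frac{\kappa}{2\lambda})$, and then fix $\varepsilon>0$ sufficiently small. Below, implied constants do not depend on $\varepsilon$. For constants $a$ and $a'$, \eqref{eq:P} gives
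\begin{equation}\label{eq:taylor}
P_D\bigl(1-a\varepsilon+O(\varepsilon^2),\ \alpha-(a'\varepsilon\lambda+O(\varepsilon^2))\mathbf 1_d\bigr)=(a'-a)\varepsilon P_{D-1}(1,\alpha)+O(\varepsilon^2).
\end{equation}
Such types lie in $\Omega_{D-1}$. By Theorem \ref{thm:noncritical}, generic forms of such a type are thus $D$-regular if $a'>a$, and generate everything in degree $D$ if $a'<a$.

Let $m=\lfloor\varepsilon n\rfloor$, and let $w=\varepsilon^2n+O(1)$ be prime to the characteristic. Divide the variables into a set $X$ of size $m$, sets $Y_1,\dots,Y_j$ of size $w$ with union $Y$, and the remaining set $V$. Put
\[
S=k[V,Y],\qquad\mathfrak j=(V)+(Y_1)^2+\dots+(Y_j)^2\subseteq S,
\]
so that $R=S[X]$ and $S/\mathfrak j=\Lambda$.

We divide the forms into two sequences $b$ and $h$. The sequence $b$ has one form of degree $d$ for each monomial of degree $d$ in $(X)^2$, hence at most $\varepsilon^2n^d$ forms. Within $h$ we mark subsequences $h^-\subseteq h^+$ of forms of degree $d$, of lengths
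\[
s_\pm=\lfloor(1\pm\delta)\varepsilon\lambda n^d\rfloor .
\]

\medskip
\emph{Step 1: the choice of $h$.} Choose the forms of $h$ generic in $\mathfrak j$, and put $A=S/(h)$ and $\mathfrak b=\mathfrak jA$. Then $A/\mathfrak b=\Lambda$, and the type of $A$ lies in $\Gamma$. We claim that
\begin{enumerate}[label=(\alph*)]
\item $A$ is $j$-good and $\mathfrak b_j=\mathfrak b_eA_{j-e}$;
\item $h\setminus h^-$ generates $S_D$;
\item $h^+$ detects the syzygies of $h$.
\end{enumerate}

Modulo $Y$, the forms $h$ become generic in $k[V]$. Include the variables $Y$ among the linear forms in the definition of a good algebra. Theorem \ref{thm:noncritical} then gives the required regularity for $z'<\lim|V|/n$, and for larger $z'$ it follows by passing to subsequences. The ideal $\mathfrak j$ is generated in degrees at most two, which gives the second part of (a) for $d\ge3$. If $d=2$, then $h$ contains more than $\dim(\mathfrak j/(V))_2$ generic quadrics of $\mathfrak j$. Hence $\mathfrak b$ is generated by $V$, and (a) holds in this case too.

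Conditions (b) and (c) are open, so it suffices to find an example for each. For (b), specialize $O(\varepsilon^2)n^d$ forms of $h\setminus h^-$ to the monomials of degree $d$ in $(Y)\cap\mathfrak j$. These generate $(Y)_D$, because a monomial of degree $D$ in $(Y)$ either involves $V$ or has two factors in one of the $D-1$ sets $Y_a$. Take the other forms of $h\setminus h^-$ generic in $k[V]$. They generate $k[V]_D$ by \eqref{eq:taylor} with $a=1$ and $a'=1-\delta$.

For (c), we construct $h$ in $k[V]$ by Lemma \ref{lem:adding}. This suffices, since adjoining $Y$ does not change $H_1(h)_D$ for a $(D-1)$-regular sequence. Write $V=V_0\sqcup X'$ with $m'=|X'|=\lfloor2D\varepsilon n\rfloor$. Let the forms $q$ of the lemma correspond to
\[
s'=\lfloor(2D-\delta/2)\varepsilon\lambda n^d\rfloor
\]
forms of degree $d$ in $h\setminus h^+$, followed by $h^+$. Let $v$ correspond to the rest of $h$, and take $v$ and $q$ generic in $k[V_0]$.

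The sequence $v$ is $D$-regular, by \eqref{eq:taylor} with $a=1+2D$ and $a'=a+\delta/2$. The algebra $k[V_0]/(v,q)$ is $(D-1)$-good, with type within $O(\varepsilon)$ of $(1,\alpha)$. Moreover,
\[
\lim\frac{s'}{m'n^{d-1}}=\Bigl(1-\frac{\delta}{4D}\Bigr)\lambda,\qquad
\lim\frac{s'+s_+}{m'n^{d-1}}=\Bigl(1+\frac{2+\delta}{4D}\Bigr)\lambda .
\]
The first limit and Proposition \ref{prop:free} give hypothesis (ii) for a generic matrix. Hypothesis (i) is empty if $d=D$. If $d<D$, it follows from the second limit and Proposition \ref{prop:free} in degree $D-2$, because at $(1,\alpha)$ Lemma \ref{lem:numerics}b gives
\[
\frac{P_{D-2}}{P_{D-1-d}}=\lambda\frac{\rho_{D-d}}{\rho_{D-1}}\ge\lambda\frac{D-1}{D-d}>\Bigl(1+\frac1D\Bigr)\lambda .
\]
Lemma \ref{lem:adding}, with new variables $X'$, now proves (c).

\medskip
\emph{Step 2: the choice of $b$.} Write $X=X_1\sqcup X_2$ with $|X_2|=\lfloor\delta m\rfloor$. For a set of variables $X_*\subseteq X$, let $X_*A_{D-1}$ denote the span of their multiples by $A_{D-1}$. Choose $b$ generic in $R_d$. We claim that, in $A[X]$,
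\begin{enumerate}[label=(\alph*),start=4]
\item $A[X]_D=(b)_D+XA_{D-1}$;
\item $b$ is $D$-regular and $(b)_D\cap X_1A_{D-1}=0$.
\end{enumerate}
Both conditions are open, since $\dim(b)_D$ is constant among $D$-regular sequences. Condition (d) holds for the monomials of degree $d$ in $(X)^2$, because $A_D=0$ by (b).

For (e), it suffices to find a $D$-regular sequence in $(X_2)$. By (a), there is a constant $c>0$, independent of $\varepsilon$, such that a generic set $y$ of $\lfloor cn\rfloor$ linear forms is $(D-1)$-regular on $A$. Hence there is a graded free $k[y]$-module $F$ with a map $F\to A$ that is bijective in degrees below $D$. The induced map $F[X]\to A[X]$ is bijective in degrees below $D$, and also in degree $D$ on the multiples of $X$.

It follows that a $D$-regular sequence in $k[X_2,y]$ contained in $(X_2)$ is $D$-regular on $A[X]$. Lemma \ref{lem:sparse} provides such a sequence of length at least $c'\delta\varepsilon n^d$, where $c'>0$ does not depend on $\varepsilon$. This exceeds $\varepsilon^2n^d$, which proves (e).

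\medskip
\emph{Step 3: the deformation.} By (a) and (e), the sequence $(h,b)$ is $(D-1)$-regular in $R$, and the long exact sequences of Koszul homology give
\[
H_1(h,b;R)_D=H_1(h;R)_D=H_1(h;S)_D=:K.
\]
By (c), we may regard $K$ as a subspace of $A_{D-d}^{s_+}$. By (b), every combination of $h^-$ of degree $D$ can be completed to a syzygy of $h$. So $K$ projects onto the $s_-$ factors belonging to $h^-$.

Identify $XA_{D-1}$ with $A_{D-1}^m$, and put $J=(b)_D\cap XA_{D-1}$. By (d),
\[
H_0(h,b;R)_D=A_{D-1}^m/J,
\]
and by (e), $J$ intersects trivially the sum of the factors belonging to $X_1$. Our choice of $\delta$ makes $(K,J)$ a $\kappa$-tame pair. Proposition \ref{prop:exact} applies with $\eta=\varepsilon^2$. It gives a matrix $(g_{il})$ with entries in $S_{d-1}$ for which
\[
K\longrightarrow A_{D-1}^m/J
\]
has maximal rank.

Let $f_\tau$ be obtained from $(h,b)$ by adding $\tau\sum_ig_{il}X_i$ to the $l$th form of $h^+$ for every $l$, where $X_i$ now runs through the individual variables of $X$. The map that this perturbation induces from the kernel to the cokernel of the first Koszul differential in degree $D$ factors through $K$, and there it is the map just displayed.

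By \eqref{eq:perturb}, for generic $\tau$ the rank of this differential increases by at least $\min(\dim K,\dim A_{D-1}^m/J)$. The rank of the second differential does not decrease. Hence $H_0(f_\tau)_D=0$ or $H_1(f_\tau)_D=0$. As $f_\tau$ is $(D-1)$-regular, it either generates $R_D$ or is $D$-regular. Both conditions are open, so we have reached a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Choose $N$ so that Theorem \ref{thm:dichotomy} holds in all degrees up to $D$, and let $f$ be the sequence of generators. If $(R/I)_i\ne0$ for some $i\le D$, then $f$ is $i$-regular, so $\chi_i(f)=\dim(R/I)_i>0$. If $i\le D$ is the first degree with $(R/I)_i=0$, then $f$ is $(i-1)$-regular, so $\chi_i(f)=-\dim H_1(f)_i\le0$. Thus the series \eqref{eq:froberg} is truncated exactly in that degree.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:dense}]
Choose $c$ with $c^{1-d}<\varepsilon$, and divide the variables into $c$ blocks of nearly equal size. For large $n$, fewer than $\varepsilon n^d$ monomials of degree $d$ are supported in a single block. They generate $R_D$ for $D=c(d-1)+1$, so $(R/I)_D=0$. By Theorem \ref{thm:main}, the two series agree up to degree $D$, and both vanish from there on.
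\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:squares}]
The differential of $(f_1,\dots,f_s)\mapsto\sum f_i^2$ has image $(f_1,\dots,f_s)_{2d}$. So the map is dominant if and only if $s$ generic forms generate $R_{2d}$. The stated inequality says that $\chi_{2d}(f)\le0$, and by Theorem \ref{thm:main} it is sufficient. The smallest sufficient $s$ is at most $\dim R_d$. For this $s$ the $\binom s2$ Koszul relations are independent, so the inequality holds.
\end{proof}

\section{Discussions}\label{sec:discussions}

The closest earlier result is \cite[Theorem 2]{BDL}, which is the case of Theorem \ref{thm:main} where all generators have degree $d$ and $D=2d-1$. Its proof, like those in \cite{HL} and \cite{Au}, bounds the dimension of the variety of pairs consisting of forms and a relation between them. Nenashev \cite{Ne}, and Blomenhofer and Casarotti \cite{BC}, give criteria for the multiples of the generators to be independent or to span. These criteria leave out an interval around the critical number of generators. None of these arguments determines a non-zero value of the Hilbert function in the presence of Koszul relations. In four variables, Wang \cite{Wang} has recently obtained the predicted values for six forms in ranges of degrees that extend beyond $2d$.

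Several ingredients of our proof have precedents. The statement of Theorem \ref{thm:main} is analogous to the asymptotic theorem of Alexander and Hirschowitz on multiple points \cite{AH}, and Section \ref{sec:matrices} relies on Hirschowitz's Horace method \cite{Hi}. Over a fixed polynomial ring, maximal rank for large generic matrices of forms is studied by Coskun, Huizenga and Smith \cite{CHS}. Theorem \ref{thm:noncritical} can be viewed as a counterpart for symmetric tensors of the tightness of Shearer's bound in the quantum local lemma, due to He, Li, Sun and Zhang \cite{HLSZ}.

The matrix $L(\tau)$ in Lemma \ref{lem:fourier} is the rank extractor of Forbes and Shpilka \cite{FS}, a variant of that of Gabizon and Raz \cite{GR}. Its factorization is that of Cooley and Tukey \cite{CT}, and encoding a product by a bidiagonal block matrix is a standard linearization. Reserving a small structure to correct the error left by an approximate solution is the idea of the absorbing method in combinatorics.

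We have not proved the Fr\"oberg conjecture in full. The proof uses compactness and gives no explicit value of $N$, so it does not replace results valid for all $n$, such as \cite{HL} and \cite[Theorem 1]{BDL}. When the number of generators of each degree $e$ is $o(n^e)$, the degree in which the series is truncated tends to infinity with $n$, and Theorem \ref{thm:main} determines only an initial part of the series. Going further along these lines would require versions of Propositions \ref{prop:tame} and \ref{prop:exact} in which $j$ grows with $n$.

\end{document}
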